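\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bi}{\mathbf i}
\newcommand{\bz}{\mathbf z}
\newcommand{\ttT}{\mathtt T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
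\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fF}{\mathfrak F}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}.}

\begin{document}

\title[Large subvarieties are horizontal]
{Large subvarieties with dense monodromy in quotients of flag domains are horizontal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a non-classical flag domain for a simple group, with bracket-generating horizontal distribution of codimension $\nu$. We prove that a proper analytic subvariety of $\Gamma\backslash D$ with finite volume, Zariski dense monodromy and dimension greater than $\nu$ satisfies Griffiths transversality. No algebraic or K\"ahler hypothesis is made. We deduce that, if $\Gamma$ is arithmetic and the subvariety is definable, then it is quasi-projective and is the closure of the image of a period map.
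\end{abstract}

\keywords{Hodge theory, flag domain, Griffiths transversality}
\subjclass[2020]{32G20, 32M10, 14D07}
\maketitle

\section{Introduction}

This paper has two aims, both concerning the analytic subvarieties of a quotient $\Gamma\backslash D$ of a non-classical flag domain. The first is to show that, for subvarieties of large dimension with dense monodromy, Griffiths transversality is forced by global geometry. The second is to deduce that such subvarieties, when they are tame at infinity, are algebraic and come from period maps.

Throughout, $G$ is a connected, non-compact, simple, adjoint real Lie group with a compact Cartan subgroup, $D=G/V$ is a flag domain, and $K$ is the maximal compact subgroup containing $V$. We assume that the horizontal distribution $\cH\subset TD$ is \emph{bracket generating}. This holds for period domains whose Hodge numbers have no gaps. Any flag domain fibers holomorphically, with compact fibers, over one for which it holds (\S\ref{S:LT}). Put
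$$
  \nu \ = \ \dim D-\operatorname{rank}\cH .
$$
This is the number of independent equations in Griffiths transversality, and $D$ is non-classical exactly when $\nu>0$. For the period domain of weight two with Hodge numbers $(p,q,p)$ we have $\nu=\binom p2=\dim K/V$ and $\dim D=pq+\nu$.

Let $\Gamma\subset G$ be a torsion-free discrete subgroup, and let $X=\Gamma\backslash D$. By a \emph{subvariety} we mean an irreducible closed analytic subset $Y\subset X$. Its \emph{monodromy} is the image of $\pi_1(Y_\reg)$ in $\Gamma$, and its volume is measured with an invariant Hermitian metric. We call $Y$ \emph{horizontal} if $Y_\reg$ is tangent to $\cH$.

Our main result is the following.

\begin{theorem}\label{T:main}
Let $Y\subsetneq X$ be a subvariety of finite volume whose monodromy is Zariski dense in $G$. If $\dim Y>\nu$, then $Y$ is horizontal. More generally, $Y$ is horizontal as soon as its tangent space at a general point contains one non-zero horizontal vector.
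\end{theorem}

The proof also applies to representations that are not discrete.

\begin{theorem}\label{T:maps}
Let $M$ be a connected compact complex manifold, let $\rho:\pi_1(M)\to G$ have Zariski dense image, and let $f:\wt M\to D$ be a $\rho$-equivariant holomorphic map that is an immersion at some point. If $\nu<\dim M<\dim D$, then $f$ is horizontal; that is, it is a variation of Hodge structure.
\end{theorem}

Some hypothesis on the monodromy is needed, since Hodge loci can be large without being horizontal. When $\nu=1$ we can describe all the exceptions. These domains are the twistor spaces of the non-compact quaternionic K\"ahler symmetric spaces. They include the period domains of surfaces with $p_g=2$ and the non-classical domain of $SU(2,1)$. A \emph{flag subdomain} is an orbit $H\cdot y\subset D$ of a connected semisimple subgroup $H\subset G$ whose Lie algebra is a real Hodge substructure of $\fg$ at $y$.

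\begin{theorem}\label{T:contact}
Suppose $\nu=1$. A subvariety of $X$ of finite volume and dimension at least two is either horizontal or the image of a flag subdomain.
\end{theorem}

We then turn to algebraicity. An arithmetic quotient $X$ has a semialgebraic structure defined by Siegel sets \cite{BKT}, and we call a subvariety \emph{definable} if it is definable in the o-minimal structure $\bR_{\mathrm{an},\exp}$. Compact subvarieties are definable. By \cite{BKT}, so are Hodge loci and closures of images of period maps.

\begin{theorem}\label{T:alg}
Let $Y\subsetneq X$ be a subvariety with Zariski dense monodromy.
\begin{enumerate}
\item[(a)] If $Y$ is compact, then it is Moishezon. If in addition $\dim Y>\nu$, then it is horizontal and projective.
\item[(b)] If $\Gamma$ is arithmetic, $Y$ is definable and $\dim Y>\nu$, then $Y$ is quasi-projective, and is the closure of the image of a period map $U\to X$ from a smooth algebraic variety $U$.
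\end{enumerate}
\end{theorem}

These results are motivated by the theorem of Griffiths, Robles and Toledo \cite{GRT} that a non-classical $X$ is not algebraic when $\Gamma$ is infinite and finitely generated. They observe that $X$ nevertheless contains many algebraic subvarieties, namely compact cycles, images of period maps and quotients of Hermitian subdomains, and they draw attention to the geometry of such spaces. The theorems above say that in dimension greater than $\nu$, with dense monodromy, period images are the only tame proper subvarieties. In particular they can be recognized without reference to the horizontal distribution.

As an example, take the period domain of quintic surfaces. It has Hodge numbers $(4,44,4)$, dimension $182$, and $\nu=6$. Every subvariety with finite volume, dense monodromy and dimension between $7$ and $181$ is horizontal. By Carlson's bound \cite{Carlson}, there are none of dimension between $89$ and $181$.

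Earlier results concern $X$ itself, its divisors, or subvarieties that are assumed to be horizontal. Carlson and Toledo \cite{CT} showed that compact non-classical quotients are not K\"ahler. Liu and Shen \cite{LS} showed that non-classical lattice quotients carry no non-zero closed positive $(1,1)$-current, and hence no divisor. Bakker, Brunebarbe and Tsimerman \cite{BBT} proved that period images are quasi-projective, and we use their theorem in the last step of the proof of Theorem \ref{T:alg}(b). When $\nu=1$, the lower bound in Theorem \ref{T:maps} is sharp (Remark \ref{R:sharp}). We do not know the best bound in general.

The proofs rest on an invariant form of bidegree $(n-1,n-1)$ whose $\bi\partial\dbar$ is a sum of squares on the given $n$-dimensional subvariety (\S\ref{S:bochner}). The starting point is Demailly's integration by parts for twisted holomorphic forms on a K\"ahler manifold \cite{Demailly}. We replace the K\"ahler form by the closed, indefinite form of $D$. This produces a negative term, which is cancelled exactly by part of the curvature. For $\nu=1$ and $n=2$ the resulting positivity is due to Deschamps, Le Du and Mourougane \cite{DLM}. The use of jets to produce meromorphic functions in \S\ref{S:alg} follows Dumitrescu's treatment \cite{Dumitrescu} of Gromov's rigid geometric structures.

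\section{Flag Domains}

\subsection{Lie theory preliminaries}\label{S:LT}

Let $\fg=\fk\oplus\fq$ be the Cartan decomposition, $\theta$ the Cartan involution and $B$ the Killing form. The algebra $\fg_\bC$ is simple. Write $D$ as the $G$-orbit of $o=eP$ in the compact dual $\check D=G_\bC/P$. Fix a Cartan subalgebra in $\fv$, and choose positive roots whose root spaces lie in $\fp$. Let $\ttT\in\bi\fv$ be the element of the complexified Cartan subalgebra on which the non-compact simple roots take the value $1$ and the compact simple roots vanish. Its eigenspaces give a grading $\fg_\bC=\bigoplus\fg_j$ with
$$
  \ol{\fg_j}=\fg_{-j},\qquad \fk_\bC=\fg_{\mathrm{even}},\qquad \fq_\bC=\fg_{\mathrm{odd}}.
$$
The algebra $\fg_-=\bigoplus_{j>0}\fg_{-j}$ is generated by $\fg_{-1}$. The $\fg_0$-module $\fg_{-1}$ is a sum of non-isomorphic irreducible modules, one for each non-compact simple root \cite[\S3.2]{CS}.

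For any flag domain we have $\fp\subset\fg_{\ge0}$, and this inclusion gives the fibration mentioned in the introduction. Our standing assumption is that $\fp=\fg_{\ge0}$. Then $\fv_\bC=\fg_0$, the holomorphic tangent bundle is $TD=G\times_V\fg_-$, and $\cH=G\times_V\fg_{-1}$. The $P$-modules $\fg_{\ge-j}/\fp$ define holomorphic subbundles of $TD$.

We give $\fg_\bC$ the inner product $\langle a,b\rangle=-B(a,\theta\bar b)$. Every other representation of $G_\bC$ is also given an inner product invariant under $\fk\oplus\bi\fq$. In each of them,
\begin{equation}\label{E:adj}
  \text{$x\in\fg_{-1}$ acts nilpotently, and its adjoint is $\bar x$.}
\end{equation}

\subsection{Equivariant maps}

Let $M$ be a connected complex manifold of dimension $n$, let $\rho:\pi_1(M)\to G$ be a homomorphism, and let $f:\wt M\to D$ be an equivariant holomorphic map that is an immersion at some point. Locally write $f=g\cdot o$, with $g$ a smooth map to $G$. Then
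$$
  g^{-1}dg \ = \ \alpha+\beta+\bar\beta,\qquad \beta=\textstyle\sum_{j>0}\beta_j,
$$
where $\alpha$ has values in $\fv$, and $\beta_j$ is a $(1,0)$-form with values in $\fg_{-j}$.

A representation $R$ of $G_\bC$ defines a flat bundle on $M$. We use the frame $g$ to identify its fibers with $R$; this is well defined up to the action of $V$. The flat connection is then $\nabla=\nabla^0+\beta+\bar\beta$, where $\nabla^0=d+\alpha$ preserves the inner product and the grading.

Let $\xi,\zeta$ be holomorphic vector fields, and let $\Theta$ be the curvature of $\nabla^0$. The flatness of $\nabla$ says that $\Theta$ has type $(1,1)$ and that
\begin{align}
  \beta([\xi,\zeta]) &= \nabla^0_\xi\,\beta(\zeta)-\nabla^0_\zeta\,\beta(\xi)+[\beta(\xi),\beta(\zeta)], \label{E:20}\\
  \Theta(\xi,\bar\zeta) &= \nabla^0_{\bar\zeta}\,\beta(\xi)-\nabla^0_\xi\,\ol{\beta(\zeta)}-[\beta(\xi),\ol{\beta(\zeta)}]. \label{E:11}
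\end{align}
We identify a Hermitian form $(h_{ab})$ with the real $(1,1)$-form $\bi\sum h_{ab}\,dt_a\wedge d\bar t_b$. Define
$$
  \omega_j=\langle\beta_j,\beta_j\rangle,\qquad
  \omega=\sum_{j>0} j\,\omega_j,\qquad
  \kappa=\sum_{j>0}(-1)^{j+1}j\,\omega_j .
$$
These forms are pulled back from invariant forms on $D$, where $\omega$ is a complete Hermitian metric. Pairing \eqref{E:11} with $\ttT$ gives
\begin{equation}\label{E:kappa}
  \kappa \ = \ \bi B(\ttT,\Theta) \ = \ \bi\,dB(\ttT,g^{-1}dg).
\end{equation}
In particular, $\kappa$ is closed.

\subsection{The graded tangent space}

Let $\cF^j\subset TM$ be the kernel of $\beta_{j+1}+\beta_{j+2}+\cdots$, and put $\cF=\cF^1$. Each $\cF^j$ is the kernel of a holomorphic bundle map. So on the complement $M^\circ$ of a proper analytic subset, $f$ is an immersion and the $\cF^j$ are holomorphic subbundles. The preimage $\wt M^\circ\subset\wt M$ is connected.

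For $\zeta\in\cF^j$ we call $\beta_j(\zeta)$ its \emph{leading term}. On $M^\circ$ put
$$
  \fa_j=\beta_j(\cF^j)\subset\fg_{-j},\qquad
  \fa=\bigoplus_{j\ge1}\fa_j,\qquad \fb=\bigoplus_{j\ge2}\fa_j .
$$
Let $r_j=\dim\fa_j$, $m=r_1$ and $r=n-m$. Note that $m\ge n-\nu$, and that $f$ is horizontal if and only if $\fb=0$.

By \eqref{E:20} we have $[\cF^i,\cF^j]\subset\cF^{i+j}$, and the leading term of a bracket is the bracket of the leading terms. Hence $\fa$ is a graded subalgebra of $\fg_-$. By \eqref{E:11}, the leading term of a holomorphic section of $\cF^j$ is killed by every $\nabla^0_{\bar\zeta}$, and
\begin{equation}\label{E:curv}
  \Theta(\xi,\bar\zeta)=-[\beta(\xi),\ol{\beta(\zeta)}]\qquad\text{for }\xi,\zeta\in\cF.
\end{equation}

\subsection{Maps of finite volume}

\begin{definition}
The map $f$ has \emph{finite volume} in either of two cases: $M$ is compact; or $\rho$ has values in $\Gamma$, the induced map $M\to X$ is proper, and $\int_M\omega^n<\infty$.
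\end{definition}

A resolution $M\to Y$ of a subvariety of finite volume gives a map of finite volume, and the image of $\rho$ is the monodromy of $Y$.

If $f$ has finite volume, there are smooth compactly supported functions $\chi_k:M\to[0,1]$ tending to $1$, and a constant $C$, such that
\begin{equation}\label{E:cutoff}
  \bi\,\partial\chi_k\wedge\dbar\chi_k\le Ck^{-2}\omega,\qquad
  \pm\,\bi\,\partial\dbar\chi_k\le Ck^{-1}\omega .
\end{equation}
In the compact case take $\chi_k=1$. Otherwise let $\delta$ be the distance from a point of $\Gamma\backslash G/K$, and put $\psi(g)=\int_G\delta(gh)\phi(h)\,dh$, where $\phi$ is a smooth, compactly supported, left $K$-invariant probability density. Then $\psi$ is a proper function on $X$ with bounded first and second derivatives. Take $\chi_k=\chi(\psi/k)$ for a fixed cutoff function $\chi$.

The following lemma is the main tool of the paper. It makes no assumption on the monodromy.

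\begin{lemma}\label{L:key}
Suppose that $f$ has finite volume and $m\ge1$. Define smooth forms on $M$ by
$$
  \Xi=\bigwedge_{j\ge2}\frac{\omega_j^{r_j}}{r_j!},\qquad
  \Omega=\Xi\wedge\frac{\kappa^{m-1}}{(m-1)!}.
$$
Then $d\Omega=0$, and the following hold on $M^\circ$.
\begin{enumerate}
\item[(a)] $[\bar\fa_1,\fa_{j+1}]\subset\fa_j$ for all $j\ge1$.
\item[(b)] $\nabla^0_\xi$ preserves $\fa_2$ for all $\xi\in\cF$.
\item[(c)] $[\fa_1,\fa_1]\subset\beta(TM)$.
\end{enumerate}
\end{lemma}

\section{Proof of Lemma \ref{L:key}}\label{S:bochner}

We compute $\bi\partial\dbar\Omega$ at a point of $M^\circ$, and then integrate. Write $c_p=\bi^{p^2}$.

\step{Step 1: A local expression}
Choose a holomorphic frame $\xi_1,\dots,\xi_m$, $\zeta_1,\dots,\zeta_r$ of $TM$ adapted to the filtration, with the $\xi_a$ spanning $\cF$. Let $x_a$ and $z_i$ be the leading terms of $\xi_a$ and $\zeta_i$. We may suppose that they are orthonormal at the given point. Let $\mu$ be the product of the dual coframe, and $\vartheta$ the product of its last $r$ members. Put
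$$
  \bz=z_1\wedge\dots\wedge z_r\in\textstyle\bigwedge^r\fg_\bC,\qquad \varphi=\log|\bz|^2 .
$$
The restriction of $\omega_j$ to $\cF^j$ is pulled back from a metric on $\cF^j/\cF^{j-1}$. Multiplying the factors of $\Xi$ in decreasing order of $j$, we find
$$
  \Xi=e^\varphi c_r\,\vartheta\wedge\bar\vartheta .
$$
Thus the product of $\Xi$ with any form depends only on the restriction of that form to $\cF$, where $\kappa=\omega_1$ is positive. So $dv=\Xi\wedge\kappa^m/m!$ is a volume form on $M^\circ$. At our point $dv=e^\varphi c_n\,\mu\wedge\bar\mu$, and for every $(1,1)$-form $\sigma$,
\begin{equation}\label{E:trace}
  \bi\sigma\wedge\Omega=\sum_a\sigma(\xi_a,\bar\xi_a)\,dv .
\end{equation}

Put $\vartheta'=\partial\vartheta+\partial\varphi\wedge\vartheta$. Since $\vartheta$ is holomorphic and $\kappa$ is closed, differentiating twice gives, as in \cite{Demailly},
\begin{equation}\label{E:two}
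  \bi\partial\dbar\Omega \ = \
  e^\varphi c_{r+1}\,\vartheta'\wedge\bar\vartheta'\wedge\frac{\kappa^{m-1}}{(m-1)!}
  \ + \ \bi\partial\dbar\varphi\wedge\Omega .
\end{equation}

\step{Step 2: The first term}
Write $\vartheta'$ as the contraction of $\mu$ with $\tau\in\bigwedge^{m-1}TM$. Diagonalizing $\kappa$ shows that the first term of \eqref{E:two} is $\kappa(\tau,\tau)\,dv$, where $\kappa$ is extended to $\bigwedge^{m-1}TM$ by Gram determinants.

Up to sign, $\vartheta$ is the contraction of $\mu$ with $\xi_1\wedge\dots\wedge\xi_m$. Let $\hat\xi_a$ and $\hat\xi_{ab}$ denote this product with the indicated factors omitted. The formula for the exterior derivative gives
$$
  \tau \ \equiv \ \sum_{a<b}\pm\,[\xi_a,\xi_b]\wedge\hat\xi_{ab}
  \qquad\text{modulo }\textstyle\bigwedge^{m-1}\cF .
$$
Since $\kappa$ is definite on $\cF$, there is a $\kappa$-orthogonal splitting $TM=\cF\oplus\cF^\perp$. Let $\eta_{ab}$ be the $\cF^\perp$-component of $[\xi_a,\xi_b]$. Then
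$$
  \tau=\tau_0+\sum_{a<b}\pm\,\eta_{ab}\wedge\hat\xi_{ab},\qquad \tau_0\in\textstyle\bigwedge^{m-1}\cF,
$$
and the summands are mutually orthogonal. Now $\eta_{ab}$ lies in $\cF^2$ and has leading term $[x_a,x_b]$, while $\kappa=\omega_1-2\omega_2$ on $\cF^2$. Therefore
\begin{equation}\label{E:first}
  \kappa(\tau,\tau)=|\tau_0|^2+\sum_{a<b}|\beta_1(\eta_{ab})|^2-2\sum_{a<b}\big|[x_a,x_b]\big|^2 .
\end{equation}

\step{Step 3: The second term}
The section $\bz$ is holomorphic for $\nabla^0$, and $|\bz|=1$ at our point. By \eqref{E:curv} and \eqref{E:adj},
$$
  \partial\dbar\varphi(\xi_a,\bar\xi_a)=|(\nabla^0_{\xi_a}\bz)^\perp|^2+|\bar x_a\bz|^2-|x_a\bz|^2,
$$
where $\perp$ denotes the component orthogonal to $\bz$. The element $x_a$ preserves $\fb$ and is nilpotent, so $x_a\bz=0$.

Next, $|\bar x_a\bz|^2$ is the sum over $i$ of the squared distances from $[\bar x_a,z_i]$ to $\fb$. The $\fa_1$-components of these brackets contribute
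$$
  \sum_{i,b}\big|\langle[\bar x_a,z_i],x_b\rangle\big|^2
  =\sum_{i,b}\big|\langle z_i,[x_a,x_b]\rangle\big|^2
  =\sum_b\big|[x_a,x_b]\big|^2,
$$
because $[x_a,x_b]\in\fb$. Summed over $a$, this cancels the negative term of \eqref{E:first}. We obtain
\begin{equation}\label{E:squares}
\begin{split}
  \bi\partial\dbar\Omega=\Big(\,|\tau_0|^2&+\sum_{a,i}\operatorname{dist}\big([\bar x_a,z_i],\fa\big)^2\\
  &+\sum_a|(\nabla^0_{\xi_a}\bz)^\perp|^2+\sum_{a<b}|\beta_1(\eta_{ab})|^2\Big)\,dv .
\end{split}
\end{equation}

\step{Step 4: Integration}
By continuity, $\bi\partial\dbar\Omega\ge0$ on all of $M$. The form $\Omega$ is pulled back from an invariant form on $D$. So \eqref{E:cutoff} gives
$$
  \int_M\chi_k\,\bi\partial\dbar\Omega=\int_M\bi\partial\dbar\chi_k\wedge\Omega
  \ \le \ \frac{C'}{k}\int_M\omega^n .
$$
Letting $k\to\infty$, we see that every term of \eqref{E:squares} vanishes. The three sums give (a), (b) and (c), in that order.

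Finally, $\partial\Omega$ is a multiple of $\vartheta'\wedge\bar\vartheta\wedge\kappa^{m-1}$. Since $\tau_0=0$, the form $\vartheta'$ has degree two in $\cF^*$ with respect to $TM=\cF\oplus\cF^\perp$. The factor $\bar\vartheta$ kills the $\cF^\perp$-part of $\kappa$. So the product has degree $m+1$ in $\cF^*$, and vanishes. As $\Omega$ is real, $d\Omega=0$. \qed

\section{Proof of Theorems \ref{T:main} and \ref{T:maps}}

Both theorems follow from the next statement, applied in the first case to a resolution of $Y$.

\begin{proposition}\label{P:main}
Suppose that $f$ has finite volume, that $\rho$ has Zariski dense image, and that $\fa_1\ne0$. Then $\fa=\fa_1$ or $\fa=\fg_-$.
\end{proposition}

We keep these hypotheses throughout the section.

\subsection{Two consequences of Zariski density}

The first uses only the density of the image of $\rho$.

\begin{lemma}\label{L:sym}
Let $f'$ be an equivariant holomorphic map from $\wt M$ to a homogeneous space of $G_\bC$. Let $Y'$ be the germ of its image at a point where its rank is maximal. If a non-zero element of $\fg_\bC$ defines a vector field tangent to $Y'$, then $f'$ is a submersion at a general point.
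\end{lemma}

\begin{proof}
The locus of maximal rank is connected. By analytic continuation, the space of elements tangent to $Y'$ does not depend on the chosen point. It is therefore invariant under the monodromy, so it is an ideal, and so it is $\fg_\bC$.
\end{proof}

Lemma \ref{L:key}(a) relates $\fa$ to its complex conjugate. The second consequence of density is that the two can be moved independently.

\begin{lemma}\label{L:polar}
There is a $V$-submodule $\fl_{-1}\subset\fg_{-1}$ such that, on $M^\circ$,
$$
  \fa_1\subset\fl_{-1}\qquad\text{and}\qquad
  [\,\ol{\fl_{-1}},\fa_{j+1}]\subset\fa_j\quad\text{for all }j\ge1 .
$$
\end{lemma}

\begin{proof}
Let $P$ act on $\Gr=\prod_j\Gr(r_j,\fg_{-j})$ through its Levi quotient $V_\bC$, and put $\cG=G_\bC\times_P\Gr$. Then $\gamma=[g,\fa]$ is an equivariant holomorphic map $\wt M^\circ\to\cG$. The Zariski closure $W$ of its image is $G_\bC$-invariant. So $W=G_\bC\times_PW_o$ for a $V_\bC$-invariant subvariety $W_o\subset\Gr$.

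The conjugate variety is $\ol\cG=G_\bC\times_{\bar P}\ol\Gr$, where $\ol\Gr=\prod_j\Gr(r_j,\fg_j)$. The pairs of opposite parabolics form the open orbit $G_\bC/V_\bC$ in $G_\bC/P\times G_\bC/\bar P$. The part of $\cG\times\ol\cG$ over this orbit is $G_\bC\times_{V_\bC}(\Gr\times\ol\Gr)$. Let $Q\subset\Gr\times\ol\Gr$ be the closed $V_\bC$-invariant set of pairs $(\fs,\fs')$ with $[\fs'_1,\fs_{j+1}]\subset\fs_j$ for all $j\ge1$.

By Lemma \ref{L:key}(a), $(\gamma(y),\ol{\gamma(y)})$ lies in $G_\bC\times_{V_\bC}Q$ for every $y$. The map $(y,y')\mapsto(\gamma(y),\ol{\gamma(y')})$ is holomorphic on the product of $\wt M^\circ$ with its conjugate manifold. This product is connected, and its diagonal is totally real of maximal dimension. Hence the whole image, and with it $W\times\ol W$, lies in the Zariski closure of $G_\bC\times_{V_\bC}Q$. Thus $W_o\times\ol{W_o}\subset Q$. Take $\fl_{-1}$ to be the span of the spaces $\fs_1$, for $\fs\in W_o$.
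\end{proof}

\subsection{Lines that are constant along $\cF$}

The closed form $\Omega$ gives a version, along $\cF$, of the semisimplicity theorem for variations of Hodge structure (compare \cite[\S7]{Schmid}).

\begin{lemma}\label{L:line}
Let $R$ be a representation of $G_\bC$, and let $E\supset M\setminus M^\circ$ be a proper analytic subset of $M$. Let $\ell$ be a holomorphic line subbundle of the associated flat bundle over $M\setminus E$, preserved by $\nabla_\xi$ for all $\xi\in\cF$. Then $\fa_1$ annihilates $\ell$.
\end{lemma}

\begin{proof}
For $0\ne w\in\ell$, the $(1,0)$-form $\lambda=\langle\beta w,w\rangle/|w|^2$ does not depend on $w$, and $\bi\lambda\wedge\bar\lambda\le C\omega$.

Restrict to a holomorphic integral curve of $\cF$ with coordinate $t$. Put $\xi=\partial/\partial t$ and $x=\beta(\xi)$. On this curve we may take $w$ to be flat. Then
$$
  \nabla^0_\xi w=-xw,\qquad \nabla^0_{\bar\xi}w=-\bar xw,\qquad \nabla^0_{\bar\xi}x=0 .
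$$
Using \eqref{E:adj} we get $\lambda=-\frac12\partial\log|w|^2$ on the curve, and
\begin{align*}
  \dbar\lambda(\xi,\bar\xi)
  &=\frac{|xw|^2+|\bar xw|^2}{|w|^2}-\frac{2|\langle xw,w\rangle|^2}{|w|^4}\\
  &=\frac{\operatorname{dist}(xw,\ell)^2+\operatorname{dist}(\bar xw,\ell)^2}{|w|^2}.
\end{align*}
By \eqref{E:trace} and Lemma \ref{L:key}, $d(\bi\lambda\wedge\Omega)=\bi\dbar\lambda\wedge\Omega\ge0$.

The form $\lambda\wedge\Omega$ is locally bounded on $M$. Since $E$ has real codimension at least two, it can be cut out by functions whose differentials tend to zero in $L^1_{\mathrm{loc}}$. So Stokes' theorem applies, and
$$
  \int\chi_k\,\bi\dbar\lambda\wedge\Omega=-\int\bi\dbar\chi_k\wedge\lambda\wedge\Omega
  \ \le \ \frac{C'}{k}\int_M\omega^n .
$$
Hence $\dbar\lambda\wedge\Omega=0$. So every $x\in\fa_1$ preserves $\ell$, and, being nilpotent, annihilates it.
\end{proof}

\subsection{The distribution $\cF$ is bracket generating}

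The module $\fl_{-1}$ corresponds to a set of non-compact simple roots. Together with the compact simple roots, these define a Levi subalgebra $\fl\supset\fg_0$. We have $\fl\cap\fg_{-1}=\fl_{-1}$, and $\fl_-=\fl\cap\fg_-$ is generated by $\fl_{-1}$. Let $P'\supset P$ be the parabolic subgroup with Lie algebra $\fl+\fp$, and let $f':\wt M\to G_\bC/P'$ be induced by $f$. Then
$$
  \ker df'=\beta^{-1}(\fl_-)\supset\cF .
$$

\begin{lemma}\label{L:subm}
The map $f'$ is a submersion at a general point.
\end{lemma}

\begin{proof}
Let $L$ be the anticanonical bundle of $G_\bC/P'$, which is very ample, and put $R_d=H^0(L^d)$. For $y\in\wt M$, let $I_{d,k}(y)\subset R_d$ consist of the sections whose pull-back by $f'$ vanishes to order at least $k$ at $y$. This is the kernel of an equivariant holomorphic bundle map, so it is a subbundle off a proper analytic subset. Where $f'$ has maximal rank, it is locally constant on the fibers of $f'$. By Lemma \ref{L:line}, applied to its top exterior power, $I_{d,k}$ is preserved by $\fa_1$.

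Choose a point $y$ of maximal rank at which this holds for all $d$ and $k$. Choose $0\ne x\in\fa_1$ at $y$, and put $A=\Ad(g(y))x\in\fg_\bC$. Then $A$ preserves every $I_{d,k}(y)$.

In the analytic local ring at $f'(y)$, let $\cM$ be the maximal ideal and $\cI$ the ideal of the image germ $Y'$. Fix $s_0\in R_1$ not vanishing at $f'(y)$. Given $u\in\cI$ and $k$, there are $d$ and $s\in R_d$ with $s/s_0^d\equiv u$ modulo $\cM^k$. Then $s$ lies in $I_{d,k}(y)$, and so does $As$. Hence
$$
  A\Big(\frac{s}{s_0^d}\Big)=\frac{As}{s_0^d}-d\cdot\frac{As_0}{s_0}\cdot\frac{s}{s_0^d}\ \in\ \cI+\cM^k ,
$$
and $Au\in\cI+\cM^{k-1}$. As $k$ is arbitrary, $Au\in\cI$. So $A$ is tangent to $Y'$, and Lemma \ref{L:sym} applies.
\end{proof}

\begin{lemma}\label{L:gen}
We have $\fl=\fg_\bC$, and the Lie algebra $\fa$ is generated by $\fa_1$.
\end{lemma}

\begin{proof}
Let $\fr$ be the orthogonal complement of $\fa\cap\fl$ in $\fl_-$. If $x\in\fl_{-1}$, $u\in\fr\cap\fg_{-j}$ and $z\in\fa_{j+1}\cap\fl$, then Lemma \ref{L:polar} gives
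$$
  \langle[x,u],z\rangle=\langle u,[\bar x,z]\rangle=0 .
$$
So $\fr$ is an ideal of $\fl_-$. The graded Lie algebra $\fa\cap\fl$ is isomorphic to $\fl_-/\fr$, and is therefore generated by $\fa_1$.

At a general point consider the subbundles
$$
  \cK=\beta^{-1}(\fl_-)\ \subset\ \cK'=\beta^{-1}(\fl_-+\fg_{-1}).
$$
All leading terms of vectors in $\cK'$ lie in $\fa\cap\fl$, because $\fa_1\subset\fl$. On the other hand, $\cK=\ker df'$ is integrable and contains $\cF$. So its leading terms include all iterated brackets of elements of $\fa_1$, and these span $\fa\cap\fl$. It follows that $\cK=\cK'$. By Lemma \ref{L:subm}, $\cK'/\cK\cong\fg_{-1}/\fl_{-1}$. Hence $\fl_{-1}=\fg_{-1}$ and $\fl=\fg_\bC$.
\end{proof}

In particular, iterated brackets of sections of $\cF$ span $TM^\circ$.

\subsection{Proof of Proposition \ref{P:main}}\label{S:end}

If $\fa_2=0$, then $\fa=\fa_1$ by Lemma \ref{L:gen}. Suppose $\fa_2\ne0$, and put
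$$
  \fc=[\fg_1,\fa_2].
$$
Then $\fc\ne0$, by \eqref{E:adj} and the equality $\fg_{-2}=[\fg_{-1},\fg_{-1}]$. By Lemmas \ref{L:polar} and \ref{L:gen}, $\fc\subset\fa_1$. Let $\fm$ be the Lie algebra generated by $\fc$ and $\bar\fc$. We work on a small connected open subset of $\wt M^\circ$ where $\fc$ and $\fm$ have constant rank.

\step{Step 1: $\fm\cap\fg_-$ is generated by $\fc$}
For $\xi\in\cF$, both $\nabla^0_\xi$ and $\nabla^0_{\bar\xi}$ preserve $\fa_2$, the first by Lemma \ref{L:key}(b). So they preserve $\fc$, $\bar\fc$ and $\fm$. Their commutators preserve $\fc$ too, so by \eqref{E:curv}
\begin{equation}\label{E:norm}
  [[\fa_1,\bar\fa_1],\fc]\subset\fc .
\end{equation}
By the Jacobi identity, $\fm$ is then the sum of $[\fc,\bar\fc]$ and the two subalgebras generated by $\fc$ and by $\bar\fc$.

\step{Step 2: $\fa_1$ normalizes $\fm$}
It suffices to treat $x\in\fa_1$ orthogonal to $\fc$. Let $c\in\fc$. For all $z\in\fa_2$ we have $\langle[c,x],z\rangle=\langle x,[\bar c,z]\rangle=0$. Since $[c,x]\in\fa_2$, it is zero. By \eqref{E:norm},
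$$
  \big|[\bar c,x]\big|^2=\langle[c,[\bar c,x]],x\rangle=0 .
$$
So $x$ commutes with $\fm$.

\step{Step 3: $\fm=\fg_\bC$}
By Steps 1 and 2, $\fm$ is preserved by $\nabla_\xi=\nabla^0_\xi+\beta(\xi)$ for $\xi\in\cF$. Since $\nabla$ is flat and $\cF$ is bracket generating, the same holds for all $\xi\in TM$. As $\bar\fm=\fm$, the bundle $\fm$ is flat. In other words, $\Ad(g)\fm$ is a fixed subalgebra $\fm^*\subset\fg_\bC$.

The inclusion $\Ad(g)\fc\subset\fm^*$ is a real-analytic condition, so it holds on all of $\wt M^\circ$. Thus $\fm^*$ is the algebra generated by the spaces $\Ad(g)\fc$ and their conjugates, taken over all points of $\wt M^\circ$. It is therefore invariant under the monodromy, and is a non-zero ideal.

\medskip

By Steps 1 and 3, $\fc=\fg_{-1}$. Hence $\fa_1=\fg_{-1}$ and $\fa=\fg_-$. This proves Proposition \ref{P:main}, and with it Theorems \ref{T:main} and \ref{T:maps}. \qed

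\section{Proof of Theorem \ref{T:contact}}

Now $\fg_-=\fg_{-1}\oplus\fg_{-2}$, with $\fg_{-2}=\bC z$. The center of $\fg_-$ is $\fg_{-2}$, because the $\fg_-$-invariants in $\fg_\bC$ form an irreducible $\fg_0$-module. By \eqref{E:adj}, the antilinear map $x\mapsto[\bar x,z]$ is therefore injective on $\fg_{-1}$.

Let $M$ be a resolution of a non-horizontal subvariety $Y$ of finite volume and dimension at least two. Then $\fa_1\ne0$ and $\fa_2=\fg_{-2}$. Lemma \ref{L:key}(a) gives
\begin{equation}\label{E:quat}
  \fa_1=[\bar\fa_1,\fg_{-2}].
\end{equation}
Since $\langle[x,[\bar x,z]],z\rangle=|[\bar x,z]|^2$, it follows that $[\fa_1,\fa_1]=\fg_{-2}$. By Lemma \ref{L:key}(c), $\beta(TM)=\fa$.

What remains is a form of Gray's theorem that quaternionic submanifolds are totally geodesic \cite{Gray}. For every $\zeta\in TM$, the operator $\nabla^0_{\bar\zeta}$ preserves $\fa_1$, so $\nabla^0_\zeta$ preserves $\bar\fa_1$. By \eqref{E:quat}, $\fa_1$ is $\nabla^0$-parallel. Let $\fm$ be the algebra generated by $\fa_1$ and $\bar\fa_1$. As in Step 1 of \S\ref{S:end}, $\fm\cap\fg_-=\fa$. Since $\beta$ and $\bar\beta$ have values in $\fm$, the bundle $\fm$ is $\nabla$-parallel.

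So $\Ad(g)\fm$ is the complexified Lie algebra of a fixed connected subgroup $H\subset G$. This subgroup is semisimple, since $\fm$ is stable under $\theta$ and conjugation and is generated by nilpotent elements. At each point of $f(\wt M^\circ)$, the $H$-orbit is a flag subdomain with tangent space $df(TM)$. Hence $f(\wt M^\circ)$ is open in a single orbit. This orbit is a closed connected complex submanifold of $D$, so it is an irreducible component of the preimage of $Y$. \qed

\begin{remark}\label{R:sharp}
For $\nu=1$, Theorem \ref{T:maps} fails for curves. The cycle $K/V$ is a twistor line, and its normal bundle is a sum of copies of $\mathcal O(1)$. Let $C$ be a compact curve of genus at least two, and let $f:C\to K/V\subset D$ have large degree. Then $H^1(C,f^*TD)=0$. By Kodaira's stability theorem \cite{Kodaira}, $f$ deforms to an equivariant holomorphic map along any small deformation of the trivial representation. Such a deformation can be chosen to have Zariski dense image, using a free quotient of $\pi_1(C)$. The deformed maps are not horizontal.
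\end{remark}

\section{Proof of Theorem \ref{T:alg}}\label{S:alg}

Let $Y\subsetneq X$ be a subvariety of dimension $n$ with Zariski dense monodromy. Let $\pi:D\to X$ be the projection, and let $\wt Y$ be an irreducible component of $\pi^{-1}(Y)$.

\subsection{Differential invariants}\label{S:inv}

Let $\cJ$ be the algebraic variety of $k$-jets of $n$-dimensional submanifolds of $\check D$. Taking jets gives a $\Gamma$-equivariant holomorphic map $j:\pi^{-1}(Y_\reg)\to\cJ$. Its components in a chart are partial derivatives of some coordinates with respect to others, so $j$ is meromorphic on $\pi^{-1}(Y)$. The Zariski closure $W$ of the image of $\wt Y$ is irreducible and $G_\bC$-invariant, and so contains the whole image of $j$.

\begin{lemma}\label{L:jets}
For large $k$ and general $y\in\wt Y$, the natural map $\fg_\bC\oplus T_y\wt Y\to T_{j(y)}\cJ$ is injective.
\end{lemma}

\begin{proof}
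An element $A\in\fg_\bC$ is tangent to $j(\wt Y)$ at $j(y)$ exactly when the normal vector field it defines on $\wt Y$ has zero $k$-jet at $y$. As $k$ grows, these subspaces of $\fg_\bC$ decrease to the space of elements tangent to the germ of $\wt Y$. That space is zero by Lemma \ref{L:sym}. Finally, $j$ is an immersion, and injectivity fails only on an analytic subset.
\end{proof}

Fix such a $k$. By Rosenlicht's theorem \cite{Rosenlicht}, a dense invariant open subset of $W$ has a geometric quotient by $G_\bC$. After shrinking, the quotient map is smooth, and its fibers are the orbits. By Lemma \ref{L:jets} its composition with $j$ is an immersion at a general point. So there are $n$ invariant rational functions on $W$ that pull back to meromorphic functions $\phi_1,\dots,\phi_n$ on $Y$ with $d\phi_1\wedge\dots\wedge d\phi_n\ne0$.

\begin{proof}[Proof of Theorem \ref{T:alg}(a)]
The functions $\phi_i$ show that $Y$ is Moishezon. If $\dim Y>\nu$, then $Y$ is horizontal by Theorem \ref{T:main}. So is each of its subvarieties, being dominated by a subvariety of a resolution of $Y$. By \eqref{E:kappa}, a positive multiple of $\kappa$ is the Chern form of a line bundle on $X$, and $\kappa$ is positive on $\cH$. The Nakai--Moishezon criterion shows that this bundle is ample on $Y$.
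\end{proof}

\subsection{Definable sets have finite volume}

From now on $\Gamma$ is arithmetic in a $\bQ$-form of $G$, and $Y$ is definable. This means that $\pi^{-1}(Y)\cap\fF$ is definable, where $\fF\subset D$ is a finite union of semialgebraic Siegel sets, taken with respect to $K$, such that $\pi(\fF)=X$. We use the basic facts of o-minimal geometry freely \cite{vdD}.

\begin{lemma}\label{L:vol}
A definable complex submanifold of $D$ contained in $\fF$ has finite volume.
\end{lemma}

\begin{proof}
Let $NAL$ be the Langlands decomposition of a rational parabolic subgroup with respect to $K$, with simple roots $\alpha_i$. A Siegel set consists of points $uaw\cdot o$, where $u\in N$ and $w\in LK$ lie in relatively compact sets, and the coordinates $t_i=a^{-\alpha_i}$ of $a\in A$ are bounded. For $g=uaw$ we have
$$
  g^{-1}dg=\Ad(w^{-1}a^{-1})(u^{-1}du)+\Ad(w^{-1})(a^{-1}da)+w^{-1}dw .
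$$
The first term is polynomial in the $t_i$, and the second has values in $\fq$. So the $\fk$-component of $g^{-1}dg$ extends smoothly across $t_i=0$. By \eqref{E:kappa}, so does
$$
  \omega=\kappa+2\sum_{j\ \mathrm{even}}j\,\omega_j .
$$
In the coordinates $(u,t,w\cdot o)$ the Siegel set is bounded, and a bounded definable set has finite Hausdorff measure in its own dimension.
\end{proof}

Assume now that $\dim Y>\nu$. By Lemma \ref{L:vol} and Theorem \ref{T:main}, $Y$ is horizontal.

\subsection{A finite covering}

The variety $W$ is a homogeneous bundle over $\check D$, and by Lemma \ref{L:jets} its general orbit has dimension $\dim G_\bC$. So we can choose a dense invariant open set $W^\circ\subset W$, and a locally closed subvariety $\Sigma\subset W^\circ$ lying over $o$, such that
\begin{equation}\label{E:slice}
  G_\bC\times\Sigma\longrightarrow W^\circ\quad\text{is finite and \'etale.}
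\end{equation}
We may suppose that the $n$ invariants of \S\ref{S:inv} are regular on $W^\circ$. Let $Y^\circ\subset Y_\reg$ be the set where $j$ takes values in $W^\circ$ and the $d\phi_i$ are independent. Since $j$ is meromorphic, $Y\setminus Y^\circ$ is a proper analytic subset. The map
$$
  \Phi=(\phi_1,\dots,\phi_n):Y^\circ\longrightarrow\bC^n
$$
is a definable local biholomorphism, so it has finite fibers. Let $S\subset\bC^n$ be the closed definable set of points near which $\Phi$ is not proper.

\begin{lemma}\label{L:frontier}
We have $\dim_\bR S\le2n-2$.
\end{lemma}

\begin{proof}
Decompose $\bC^n$ into finitely many cells so that, over each open cell $C$, the map $\Phi$ is a trivial finite covering whose sheets lift to definable holomorphic maps $\sigma:C\to\fF$. The open cells do not meet $S$, so $\dim_\bR S\le2n-1$.

Suppose equality holds. Near a general point, $S$ is a $C^1$ real hypersurface whose two sides lie in open cells, and the corresponding maps $\sigma$ extend continuously from each side to $S$, with values in $\check D$. At each point of $S$, one of these boundary values lies outside $\pi^{-1}(Y^\circ)$, since $\Phi$ is not proper there. So, for one $\sigma$ and one open piece of $S$, either all the boundary values lie in $\pi^{-1}(Y\setminus Y^\circ)$, or all lie in $\partial D$.

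In the first case, local equations of $\pi^{-1}(Y\setminus Y^\circ)$ pull back to holomorphic functions that vanish on a piece of the boundary. They vanish identically by Rad\'o's theorem, although $\sigma$ has values in $\pi^{-1}(Y^\circ)$.

In the second case, restrict $\sigma$ to a complex line transverse to $S$, and consider a family of parallel segments in this line that end on $S$. Their images have infinite length, because $D$ is complete. By the Cauchy--Schwarz inequality they sweep out infinite area. As $\sigma$ is injective, this contradicts Lemma \ref{L:vol}.
\end{proof}

Thus $\bC^n\setminus S$ is connected, and $\Phi$ is a finite covering over it. Moreover,
\begin{equation}\label{E:rational}
  \text{a definable holomorphic function on $\bC^n\setminus S$ is rational.}
\end{equation}
Indeed, choose a small polydisc in $\bC^n\setminus S$ such that each line through it parallel to a coordinate axis meets $S$ in a finite set. On these lines the function is rational, since a definable function has no essential singularity. A holomorphic function that is rational in each variable separately is rational \cite[Ch.~IX]{BM}.

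\subsection{The period map}

\begin{proof}[Proof of Theorem \ref{T:alg}(b)]
By \eqref{E:slice}, locally on $\pi^{-1}(Y^\circ)$ we can write $j(y)=h(y)s(y)$ in finitely many ways, with $h$ and $s$ holomorphic maps to $G_\bC$ and $\Sigma$. Note that $y=h(y)\cdot o$. The forms $h^{-1}dh$ are unchanged by the action of $\Gamma$, so they descend to a finitely-valued definable holomorphic $1$-form on $Y^\circ$. Its coefficients with respect to the $d\phi_i$ are finitely-valued functions on $\bC^n\setminus S$. By \eqref{E:rational}, applied to their symmetric functions, they are algebraic.

Fix one branch $h$, regarded as a germ on $\bC^n$. There is a connected variety $U$, finite and \'etale over a Zariski open subset of $\bC^n$, on which $h^{-1}dh$ is regular. This form satisfies the Maurer--Cartan equation. So $h$ continues to a map $\wt U\to G_\bC$, equivariant for a representation of $\pi_1(U)$.

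Let $U'\subset U$ be the complement of the preimage of $S$. By Lemma \ref{L:frontier}, $U'$ is connected and $\pi_1(U')\to\pi_1(U)$ is surjective. Continuation along loops in $U'$ permutes the branches of $h$ described above, and modulo $\Gamma$ there are finitely many of them. After replacing $U$ by a finite \'etale cover, we may therefore assume that the representation has values in $\Gamma$.

The map $F=h\cdot o:\wt U\to\check D$ sends the preimage of $U'$ into $\pi^{-1}(Y)$, so it is horizontal. By Lemma \ref{L:frontier}, each point of $U\setminus U'$ is the center of a holomorphic disc that meets $U\setminus U'$ only there. A horizontal holomorphic map from a punctured disc to $D$ extends to the disc, with values in $D$ \cite[Theorem 9.5]{Griffiths}. Hence $F(\wt U)\subset D$.

We have obtained a period map $U\to X$ whose image lies in $Y$ and contains an open subset of $Y$. By \cite[Theorem 1.1]{BBT}, a period map factors as a dominant algebraic map to a quasi-projective variety $Y_1$, followed by a closed analytic immersion $Y_1\to X$. The subvarieties $Y_1$ and $Y$ are irreducible of dimension $n$ and share an open set. So they are equal.
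\end{proof}

\end{document}
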